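\documentclass[12pt]{amsart}
\usepackage{amssymb,amsmath,amsthm,url}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{maintheorem}{Theorem}
\renewcommand{\themaintheorem}{\Alph{maintheorem}}
\newtheorem{maincorollary}[maintheorem]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem*{question}{Question}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\CP}{\mathbb{CP}}
\newcommand{\bfL}{\mathbf L}
\newcommand{\cP}{\mathcal P}
\newcommand{\wt}[1]{{\widetilde{#1}}}
\DeclareMathOperator{\Sq}{Sq}
\DeclareMathOperator{\sign}{sign}

\begin{document}

\title[Wall's question for groups with boundary]{Wall's question for Poincar\'e duality groups with boundary}
\author{Claude}
\date{Autonomous unpublished manuscript}

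\begin{abstract}
Wall asked whether every Poincar\'e duality group is the fundamental group of a closed aspherical manifold. We show that the corresponding question for finitely presented Poincar\'e duality groups with boundary has a negative answer in every dimension $n \geq 11$, and that the failure can be almost as large as general position allows. For infinitely many $n$ there is an aspherical Poincar\'e pair of dimension $n$ whose fundamental group acts properly on no contractible topological manifold of dimension less than $2n-6$; dimension $2n-2$ always suffices. The same lower bound holds for embeddings in Poincar\'e duality groups which satisfy the Farrell-Jones Conjecture. The closed case of Wall's question is not settled here.
\end{abstract}

\maketitle

We study the existence problem for compact aspherical manifolds: given a group $\pi$ and an integer $n$, is there a compact aspherical topological $n$-manifold, possibly with boundary, whose fundamental group is $\pi$? A necessary condition is that $K(\pi,1)$ be the ambient space of a Poincar\'e pair of dimension $n$. In the terminology of J.~Davis and Hillman \cite{DH1}, $\pi$ must underlie a {\em Poincar\'e duality group with boundary} of dimension $n$. One may ask whether this condition is sufficient.

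\begin{question}
Let $(X,Y)$ be a Poincar\'e pair of dimension $n$, with $X$ a finite aspherical complex. Is $\pi_1X$ the fundamental group of a compact aspherical $n$-manifold?
\end{question}

Only the group is to be realized. The boundary of the manifold need have nothing to do with $Y$.

When $Y$ is empty this is Wall's problem \cite{Wall79}, for groups with a finite classifying space. The counterexamples of M.~Davis \cite{Davis98} are not finitely presented. A counterexample of dimension four with a finite classifying space was given recently in \cite{OA}. We know of none in higher dimensions.

When $Y$ is a nonempty closed manifold, Davis and Hillman prove that the answer is yes if $n \geq 5$ and $\pi_1X$ satisfies the Farrell-Jones Conjecture (FJC) in $K$- and $L$-theory. Following a suggestion of Weinberger, they also construct a Poincar\'e pair with $X$ aspherical which is not homotopy equivalent to a manifold pair (\cite{DH1}; see also \cite[\S13]{DH2}). That example does not answer the Question. It is the mapping cylinder of a spherical fibration over a compact aspherical manifold $N$, and the product of $N$ with a disc is a manifold with the same dimension and the same group.

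Our main theorem gives a negative answer in high dimensions. Compactness plays no role, and extra dimensions are of little help.

\begin{maintheorem} \label{main}
Let $m \geq 4$ be a power of $2$ and let $n \geq 2m+3$. There is a group $\pi$ with the following properties.
\begin{enumerate}
\item There is a Poincar\'e pair $(X,Y)$ of dimension $n$ with $Y$ nonempty and $X$ a finite $K(\pi,1)$.
\item If $\pi$ acts properly on a contractible, or merely acyclic, topological manifold of dimension $d$, then
$$
d \geq n+2m-3.
$$
\item $\pi$ has no proper subgroup of finite index.
\end{enumerate}
\end{maintheorem}

By (3), the answer stays negative if one asks only for a virtual realization. The bound in (2) is close to the best possible.

\begin{maincorollary} \label{sharp}
\begin{enumerate}
\item The Question has a negative answer for every $n \geq 11$.
\item If $n = 2^k+3$ with $k \geq 3$, there is an aspherical Poincar\'e pair of dimension $n$ whose group is not the fundamental group of any aspherical manifold of dimension less than $2n-6$.
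\item If $(X,Y)$ is a Poincar\'e pair of dimension $n \geq 4$ with $X$ finite and aspherical and $Y$ nonempty, then $\pi_1X$ is the fundamental group of a compact aspherical manifold of dimension $2n-2$.
\end{enumerate}
\end{maincorollary}

The reflection group trick \cite{Davis83} embeds the fundamental group of a compact aspherical $n$-manifold with triangulable boundary in a Poincar\'e duality group of dimension $n$. It is tempting to attack Wall's problem by closing up an exotic Poincar\'e pair in a similar way. The next theorem shows that, among groups satisfying the FJC, there is no general procedure of this kind.

\begin{maintheorem} \label{closed}
Let $m$, $n$ and $\pi$ be as in Theorem \ref{main}. Let $\Gamma$ be an orientable Poincar\'e duality group of dimension $d$ with a finite classifying space. Suppose that the assembly map $H_*(B\Gamma;\bfL) \to L_*(\Z\Gamma)$ is injective, as it is when $\Gamma$ satisfies the FJC. If $\Gamma$ contains $\pi$, then $d \geq n+2m-3$.
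\end{maintheorem}

We do not prove or disprove Wall's conjecture for closed manifolds of dimension at least five.

The least dimension of a contractible manifold on which a group acts properly is its {\em action dimension}, introduced by Bestvina, Kapovich and Kleiner \cite{BKK}. Their lower bounds come from the van Kampen obstruction, which is homological in nature; see also \cite{Av}. Theorem \ref{main} needs an obstruction which distinguishes manifolds from Poincar\'e pairs, and which survives every change of boundary and of tangent bundle.

Here is the idea. The space $X$ is obtained from a closed aspherical $(n-1)$-manifold $B$ by attaching cells below the middle dimension. The tangent bundle of $B$ extends over the new cells as a spherical fibration, so they can be attached as Poincar\'e handles to $B \times I$. On the other hand, the new cells kill enough rational homology that {\em every} topological bundle over $X$ has trivial Stiefel-Whitney classes on $B$ in degrees $1,\dots,2m-1$. The reason is that the rational Pontryagin classes of a topological bundle constrain its Stiefel-Whitney classes, while a spherical fibration has no rational characteristic classes. In a manifold homotopy equivalent to $X$, the normal Stiefel-Whitney classes of $B$ are then those of $B$ in Euclidean space, in this range, and Whitney's argument bounds the codimension.

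Several ingredients are known. The use of bundle obstructions to build exotic aspherical objects goes back to M.~Davis and Hausmann \cite{DHa}, and the example of \cite{DH1} also rests on a nonreducible Spivak fibration. The congruences between $L$-classes and Stiefel-Whitney classes belong to the theory of Morgan-Sullivan \cite{MS} and Brumfiel-Morgan \cite{BM}. Lemma \ref{join} is a variant of relative hyperbolization \cite{DJW}, and Proposition \ref{thicken} is Poincar\'e surgery below the middle dimension \cite{HV}. The new step is to make the group itself exclude all possible tangent bundles.

Section \ref{background} fixes notation and states three results which we quote. Section \ref{classes} treats Stiefel-Whitney classes of topological bundles. Section \ref{groups} constructs the groups and Section \ref{pairs} the Poincar\'e pairs. Section \ref{actions} proves Theorem \ref{main} and Corollary \ref{sharp}. Section \ref{overgroups} proves Theorem \ref{closed}.

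\section{Poincar\'e pairs, bundles, and aspherical models} \label{background}

Manifolds are topological unless we say otherwise. Poincar\'e complexes and pairs are as in \cite{Wall67} and \cite{DH1}. Bundles and spherical fibrations are stable unless a fibre is specified. A {\em topological bundle} is classified by a map to $BTOP$, and an oriented spherical fibration by a map to $BSG$. The homotopy groups of $BSG$ are finite, so $[K,BSG]$ is a finite abelian group for every finite complex $K$. We write $\tau_M$ for the tangent bundle of a manifold $M$ and for its underlying spherical fibration. The Spivak fibration of $M$ is the inverse of $\tau_M$.

The Stiefel-Whitney classes of a spherical fibration $\xi$ are defined by $\Sq U = w(\xi) U$, where $U$ is the Thom class. For a manifold or Poincar\'e complex $M$, let $w(M)$ be the total class of the inverse of the Spivak fibration. The operation $\Sq^j$ is decomposable unless $j$ is a power of $2$. Hence:
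\begin{equation} \label{power}
\text{the least $j>0$ with $w_j(\xi) \neq 0$, if there is one, is a power of $2$.}
\end{equation}
The Wu classes are given by $v(\xi) = \Sq^{-1}w(\xi)$. Topological bundles have rational Pontryagin classes, and the Hirzebruch signature theorem holds for closed oriented manifolds \cite{KS}.

We write $\lambda$ for the Hopf line bundle over $\CP^r$, and $x$ for its Euler class or the mod $2$ reduction of that class.

\begin{theorem}[Davis-Januszkiewicz \cite{DJ}] \label{hyp}
Let $M$ be a closed connected oriented $PL$ manifold. There are a closed connected oriented aspherical $PL$ manifold $M'$ and a map $h : M' \to M$ of odd degree with $h^*\tau_M \cong \tau_{M'}$.
\end{theorem}

Such a map is injective on mod $2$ cohomology.

\begin{theorem}[Leary \cite{Leary}] \label{KT}
For each finite connected simplicial complex $K$ there are a finite aspherical cubical complex $TK$ and a map $t : TK \to K$ inducing an isomorphism on integral homology. If $\dim K \neq 2$, then $\dim TK = \dim K$. If $K'$ is a connected subcomplex of $K$, then $TK'$ is a subcomplex of $TK$, and $t$ restricts to the corresponding map $TK' \to K'$.
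\end{theorem}

\begin{theorem}[Klein {\cite[Theorem A]{Klein}}] \label{embed}
Let $K$ be a finite connected complex of dimension $k$, let $Y$ be a connected Poincar\'e complex of dimension $d \geq k+3$, and let $f: K \to Y$ be $(2k-d+2)$-connected. Then $f$ underlies a Poincar\'e embedding. That is, $Y$ is a homotopy pushout $K \cup_A C$, where $(K,A)$ and $(C,A)$ are Poincar\'e pairs of dimension $d$ with fundamental classes induced from $Y$, and $A \to K$ is $(d-k-1)$-connected.
\end{theorem}

We use this only when $d \geq 2k+2$, where the hypothesis on $f$ is automatic.

\section{Stiefel-Whitney classes of topological bundles} \label{classes}

The proposition below is where topological bundles and spherical fibrations part company. A congruence mod $2$ for the signature only sees squares of Stiefel-Whitney classes, which would cost us a factor of two in the range of degrees. So we work mod $4$.

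\begin{proposition} \label{congruence}
Let $\xi$ be an oriented topological bundle over a finite complex $K$, and suppose that its rational Pontryagin classes vanish.
\begin{enumerate}
\item $\langle w_2(\xi)^2, z \rangle = 0$ for every $z \in H_4(K;\Z)$.
\item Let $k \geq 1$ be a power of $2$, and suppose that $w_i(\xi) = 0$ for $0 < i < 4k$. Then $\langle w_{4k}(\xi), z \rangle = 0$ for every $z \in H_{4k}(K;\Z)$.
\end{enumerate}
\end{proposition}

\begin{proof}
We begin with a universal formula. The Hirzebruch class $L_k$ is the rational image of a class in $H^{4k}(BSO;\Z_{(2)})$ whose mod $2$ reduction is $v_{2k}^2$; see \cite[\S3]{MS}. The Pontryagin square $\cP(v_{2k}) \in H^{4k}(BSO;\Z/4)$ has the same mod $2$ reduction. The difference of the two classes mod $4$ therefore comes from a class $\delta \in H^{4k}(BSO;\Z/2)$ under the inclusion $\Z/2 \to \Z/4$. Thus, for an oriented vector bundle $E$ over a closed oriented $4k$-manifold $N$,
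\begin{equation} \label{universal}
\langle L_k(E),[N] \rangle \equiv \langle \cP(v_{2k}(E)),[N] \rangle + 2 \langle \delta(E),[N] \rangle \pmod 4 .
\end{equation}
The class $\delta$ is a polynomial in the Stiefel-Whitney classes, so it can also be evaluated on topological bundles. We need two facts about it.

First, {\em $\langle \delta(\tau_N),[N] \rangle = 0$ for every closed oriented $4k$-manifold $N$.} Morita's theorem \cite{Morita}, which holds for all oriented Poincar\'e complexes of dimension $4k$, says that
\begin{equation} \label{morita}
\sign N \equiv \langle \cP(v_{2k}(\tau_N)),[N] \rangle \pmod 4 .
\end{equation}
For smooth $N$ the claim follows from \eqref{universal} and \eqref{morita}. In general the Stiefel-Whitney numbers of $N$ satisfy the Wu relations, so they are those of a closed smooth manifold \cite{Dold}. Those involving $w_1$ vanish, so this smooth manifold can be chosen oriented \cite{Wall60}. The claim follows.

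Second, {\em if $k$ is a power of $2$, then the coefficient of $w_{4k}$ in $\delta$ is $1$.} Apply \eqref{universal} to $E = 2k\lambda$ over $\CP^{2k}$. Here $w(E) = 1+x^{2k}$, so $v_{2k}(E) = 0$, and $\langle \delta(E),[\CP^{2k}] \rangle$ is the coefficient in question. Put $y = x^2$ and
$$
F = x/\tanh x = 1 + y/3 - y^2/45 + \cdots \in \Z_{(2)}[[y]].
$$
Then $F^k \equiv 1+y^k$ modulo $(2,y^{k+1})$. Squaring gives $L(E) = F^{2k} \equiv 1+2y^k$ modulo $(4,y^{k+1})$, as required.

Now let $z \in H_{4k}(K;\Z)$. Represent $\xi$ by an $\R^q$-bundle with $q$ large. Under the Thom isomorphism $z$ corresponds to a class in the Thom space. Some odd multiple of this class is represented by a map from a closed oriented smooth manifold $V$ of dimension $4k+q$ \cite{CF}. Make this map transverse to the zero section; see \cite[Essay III]{KS}, and \cite[\S9.5]{FQ} for the case $k=1$. We obtain a closed oriented $4k$-manifold $N \subset V$ and a map $u : N \to K$ such that $u_*[N]$ is an odd multiple of $z$, and such that the vector bundle $E = \tau_V|_N$ is isomorphic to $\tau_N \oplus u^*\xi$ as a topological bundle. Since the rational Pontryagin classes of $\xi$ vanish,
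\begin{equation} \label{signature}
\sign N = \langle L_k(E),[N] \rangle .
\end{equation}

For (1), take $k = 1$ and reduce \eqref{universal}, \eqref{morita} and \eqref{signature} mod $2$. They show that $w_2(E)^2$ and $w_2(N)^2$ have the same value on $[N]$. The difference of these two classes is $u^*w_2(\xi)^2$.

For (2), we have $w_i(E) = w_i(N)$ for $i < 4k$, and $w_{4k}(E) = w_{4k}(N) + u^*w_{4k}(\xi)$. In particular $v_{2k}(E) = v_{2k}(\tau_N)$. So \eqref{universal}, \eqref{morita} and \eqref{signature} give $\langle \delta(E),[N] \rangle = 0$. By the second fact, $\delta(E) = \delta(\tau_N) + u^*w_{4k}(\xi)$. By the first, $\langle u^*w_{4k}(\xi),[N] \rangle = 0$.
\end{proof}

\begin{corollary} \label{projective}
Let $K$ be a finite complex with the integral cohomology ring of $\CP^r$, where $r \geq 2$. If $\xi$ is a topological bundle over $K$ whose rational Pontryagin classes vanish, then $w(\xi) = 1$.
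\end{corollary}

\begin{proof}
The bundle is orientable since $H^1(K;\Z/2) = 0$. Every mod $2$ homology class of $K$ is the reduction of an integral class. By Proposition \ref{congruence}(1), $w_2(\xi)^2 = 0$, and so $w_2(\xi) = 0$. By \eqref{power}, a first nonzero class of positive degree would have degree $4k$ with $k$ a power of $2$. This is excluded by Proposition \ref{congruence}(2).
\end{proof}

We also need Whitney's bound on codimension, in a form which requires no embedding.

\begin{lemma} \label{whitney}
Let $W$ be either a $d$-manifold without boundary, or a covering space of a finite simplicial Poincar\'e complex of dimension $d$. In the second case let $w(W)$ be the pullback of the total Stiefel-Whitney class of the base. Let $B$ be a closed connected $b$-manifold, and suppose that $c : W \to B$ induces an isomorphism on mod $2$ homology. Then $w(W) \cdot c^*w(B)^{-1}$ vanishes in degrees greater than $d-b$.
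\end{lemma}

\begin{proof}
Use mod $2$ coefficients and identify $H^*(W)$ with $H^*(B)$. In both cases $W$ has a locally finite fundamental class $[W]$, which gives isomorphisms $H^j_c(W) \cong H_{d-j}(W)$. Wu's formula holds in the form
\begin{equation} \label{wu}
\langle w(W)^{-1} \Sq a, [W] \rangle = \langle a,[W] \rangle \qquad (a \in H^*_c(W)).
\end{equation}
Indeed, in a parallelizable smooth manifold the Steenrod squares of positive degree into the top compactly supported cohomology group vanish. Formula \eqref{wu} follows from this and the Thom isomorphism. In the first case one uses the total space of a normal bundle of $W$ in Euclidean space. In the second one uses the induced cover of the interior of a regular neighborhood of the base.

Let $U \in H^{d-b}_c(W)$ be dual to the class corresponding to $[B]$. Then $\langle yU,[W] \rangle = \langle y,[B] \rangle$ for $y \in H^*(B)$. By duality in $B$ and in $W$, multiplication by $U$ is an isomorphism $H^*(B) \to H_c^{*+d-b}(W)$. Write $\Sq U = \omega U$. Since $U$ has degree $d-b$, the class $\omega$ vanishes in degrees greater than $d-b$. Applying \eqref{wu} to $yU$, and then Wu's formula for $B$ to $y$, gives
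$$
\langle w(W)^{-1} \omega \Sq y, [B] \rangle = \langle y,[B] \rangle = \langle w(B)^{-1} \Sq y,[B] \rangle .
$$
As $\Sq$ is an automorphism of $H^*(B)$, it follows that $\omega = w(W)w(B)^{-1}$.
\end{proof}

\section{The groups} \label{groups}

A double mapping cylinder of aspherical spaces is rarely aspherical. The following lemma provides a substitute. It makes no assumption about injectivity on fundamental groups.

\begin{lemma} \label{join}
Let $\Lambda$ be a finite connected flag complex of dimension $r$. Let $f_0 : \Lambda \to B_0$ and $f_1 : \Lambda \to B_1$ be maps to finite connected aspherical complexes. There is a finite connected aspherical complex $Z$, obtained from $B_0 \sqcup B_1$ by attaching cells of dimension at most $r+1$, such that
\begin{enumerate}
\item the inclusions of $B_0$ and $B_1$ are $\pi_1$-injective;
\item $f_0$ and $f_1$ induce the same map $H_*(\Lambda;\Z/2) \to H_*(Z;\Z/2)$;
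\item the identity of $B_0 \sqcup B_1$ extends to a map from $Z$ to the double mapping cylinder of $f_0$ and $f_1$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $V$ be the vertex set of $\Lambda$. Let $R \subset [0,1]^V$ be the union of the vertices and of those faces whose free coordinates span a simplex of $\Lambda$. This is a cube complex of dimension $r+1$ in which every vertex has link $\Lambda$. The group $J = (\Z/2)^V$ acts on $R$ by reflections in the hyperplanes $x_v = 1/2$, simply transitively on the vertices. Remove the open ball of radius $1/4$ about each vertex to obtain $R^\circ$. Identify the sphere about the origin with $\Lambda$, so that the other spheres are the translates $\varepsilon\Lambda$ for $\varepsilon \in J$. We may assume that the maps $f_i$ are cellular. Form $Z$ by attaching $R^\circ$ to $B_0 \sqcup B_1$, using $f_0$ on $\Lambda$ and $f_1 \circ \varepsilon^{-1}$ on $\varepsilon\Lambda$ for every $\varepsilon \neq 1$.

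Let $Q = R^\circ \cap [0,1/2]^V$. Radial projection identifies $Q$ with $\Lambda \times [0,1]$. The outer end $\Lambda \times 1$ is a cubical complex, each cell of which lies in one of the reflecting hyperplanes. The translates of $Q$ cover $R^\circ$ and meet only along their outer ends. Send $Q$ to the half of the double mapping cylinder adjacent to $B_0$. Send every other $\varepsilon Q$, via $\varepsilon^{-1}$, to the half adjacent to $B_1$. This proves (3).

A mod $2$ cycle $z$ in $\Lambda$ is homologous in $Q$ to a cellular cycle $z'$ in the outer end. Each cell of $z'$ is fixed pointwise by a reflection, so $\sum_{\varepsilon \in J} \varepsilon z' = 0$. Hence $f_{0*}z + (|J|-1)f_{1*}z$ bounds in $Z$. Since $|J|$ is even, this proves (2).

It remains to prove (1) and asphericity. In the universal cover $\wt Z$, collapse each component of the preimage of $B_0 \sqcup B_1$ to a point. The result is a simply connected finite-dimensional cube complex $\wt R$. Each of its vertex links is a covering space of a disjoint union of copies of $\Lambda$, and so is a flag complex. By Gromov's criterion \cite[II.5.20]{BH}, $\wt R$ is CAT(0).

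Let $F$ be one of the collapsed components, and let $p$ be the corresponding vertex of $\wt R$. The complement of the open ball of radius $1/4$ about $p$ deformation retracts onto the sphere of that radius, along geodesics to $p$. So if we collapse all the components except $F$, we obtain a space into which $F$ includes by a homotopy equivalence. This inclusion factors through $\wt Z$, and therefore $F$ is simply connected. This proves (1), and shows that each $F$ is contractible. Hence $\wt Z \to \wt R$ is a homotopy equivalence, and $\wt Z$ is contractible.
\end{proof}

\begin{proposition} \label{construction}
Let $m \geq 4$ be a power of $2$ and let $b \geq 2m$. There is a finite connected aspherical complex $Z$, containing a closed connected oriented aspherical $PL$ manifold $B$ of dimension $b$, with the following properties.
\begin{enumerate}
\item $Z$ is obtained from $B$ by attaching cells of dimension at most $m+1$. The map $\pi_1B \to \pi_1Z$ is injective, and $\pi_1Z$ has no proper subgroup of finite index.
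\item The oriented spherical fibration $\tau_B$ extends over $Z$.
\item Every topological bundle $\xi$ over $Z$ satisfies $w_j(\xi|_B) = 0$ for $0 < j < 2m$.
\item The class $w(B)^{-1}$ is nonzero in degree $2m-2$.
\end{enumerate}
\end{proposition}

\begin{proof}
{\em The manifold $B$.} Apply Theorem \ref{hyp} to $\CP^m$, and take the product of the result with a torus of dimension $b-2m$. This gives $B$ and a map $h : B \to \CP^m$ which is injective on mod $2$ cohomology and satisfies $\tau_B \cong h^*\eta$, where $\eta = (m+1)\lambda$. Since $m$ is a power of $2$,
$$
w(\eta)^{-1} = (1+x)^{-1}(1+x^m)^{-1}.
$$
The coefficient of $x^{m-1}$ is $1$, which proves (4).

\smallskip
{\em Killing rational homology.} Let $C = \CP^{m/2}$, the $m$-skeleton of $\CP^m$. For each positive integer $i$ choose a map $\varphi_i : C \to C$ with $\varphi_i^*x = ix$. The set $[C,BSG]$ is finite, so there are $i < i'$ for which $\varphi_i^*\eta$ and $\varphi_{i'}^*\eta$ are equivalent as oriented spherical fibrations.

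Let $S$ be the $m$-skeleton of a triangulation of $B$. The restriction $h|_S$ is homotopic to a map $S \to C$. Let $K_1 \simeq C$ be the mapping cylinder of that map. Let $K$ be obtained from $K_1$ by attaching $C \times [0,1]$, using $\varphi_i$ at one end and $\varphi_{i'}$ at the other. By simplicial approximation, after subdividing $S$, we may take $S \subset K_1 \subset K$ to be finite simplicial complexes, with $\dim K = m+1$. By the choice of $i$ and $i'$, there is an oriented spherical fibration $\theta$ over $K$ which restricts to $\tau_B|_S$ on $S$.

The map $\varphi_i$ acts on $H_{2s}(C)$ by $i^s$. So $(i')^s - i^s$ annihilates the image of $H_{2s}(C)$ in $H_{2s}(K)$. Consequently
\begin{equation} \label{null}
\wt H_*(K_1;\Q) \to \wt H_*(K;\Q) \quad \text{is zero.}
\end{equation}

\smallskip
{\em The complex $Z$.} Theorem \ref{KT} gives $TS \subset TK_1 \subset TK$, with $\dim TS = m$ and $\dim TK = m+1$. Let $\Lambda$ be a flag triangulation of $TS$. Apply Lemma \ref{join} to
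$$
f_0 : \Lambda \xrightarrow{\ t\ } S \subset B \qquad \text{and} \qquad f_1 : \Lambda \subset TK,
$$
and call the result $Z_0$. We have $f_0^*\tau_B \simeq f_1^*t^*\theta$. So $\tau_B$ and $t^*\theta$ extend to an oriented spherical fibration over the double mapping cylinder, which we pull back to $Z_0$ by Lemma \ref{join}(3).

Higman's group $H$ has no proper subgroup of finite index, its standard generators have infinite order, and its presentation $2$-complex is aspherical \cite{Higman,DV}. Choose finitely many nontrivial elements generating $\pi_1Z_0$. They have infinite order, since $Z_0$ is a finite aspherical complex. For each of them, join a copy of this $2$-complex to $Z_0$ by an annulus which identifies the element with a standard generator of $H$. Let $Z$ be the result.

Then $Z$ is a tree of aspherical spaces with $\pi_1$-injective edge spaces. So $Z$ is aspherical and $\pi_1Z_0$ injects in $\pi_1Z$. The group $\pi_1Z$ is generated by copies of $H$, and hence has no proper subgroup of finite index. An oriented spherical fibration over a circle is trivial, so the fibration on $Z_0$ extends over $Z$. This proves (1) and (2).

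\smallskip
{\em Topological bundles over $Z$.} Let $\xi$ be such a bundle. Its restriction to $TK_1$ extends over $TK$. By \eqref{null} and Theorem \ref{KT}, the rational Pontryagin classes of $\xi|_{TK_1}$ vanish. The complex $TK_1$ has the cohomology ring of $\CP^{m/2}$, so $w(\xi|_{TK_1}) = 1$ by Corollary \ref{projective}. In particular $f_1^*w(\xi) = 1$. By Lemma \ref{join}(2), $f_0^*w(\xi|_B) = 1$.

The map $f_0^*$ is injective on mod $2$ cohomology in degrees at most $m$, because $t$ is a homology isomorphism and $S$ is the $m$-skeleton of $B$. Thus $w_j(\xi|_B) = 0$ for $0 < j \leq m$. There is no power of $2$ strictly between $m$ and $2m$, so (3) follows from \eqref{power}.
\end{proof}

\section{The Poincar\'e pairs} \label{pairs}

We now thicken $Z$ to a Poincar\'e pair whose dimension exceeds that of $B$ by one.

\begin{proposition} \label{thicken}
Let $r \geq 2$ and $n \geq 2r+1$. Let $B$ be a closed connected oriented $PL$ manifold of dimension $n-1$. Let $Z$ be a connected complex obtained from $B$ by attaching finitely many cells of dimension at most $r$. Suppose that the Spivak fibration of $B$ extends to an oriented spherical fibration $\nu$ over $Z$. Then there is a Poincar\'e pair $(X, B \sqcup Y')$ of dimension $n$ such that $X$ is homotopy equivalent to $Z$ rel $B$.
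\end{proposition}

\begin{proof}
After collapsing a forest, we may assume that no $0$-cells are attached. Attach the cells in order of increasing dimension, giving $B = Z_0 \subset Z_1 \subset \cdots \subset Z$. We construct oriented Poincar\'e pairs $(X_i, B \sqcup Y_i)$ of dimension $n$ such that
\begin{enumerate}
\item there is a homotopy equivalence $X_i \to Z_i$ rel $B$ under which $\nu$ pulls back to the Spivak fibration;
\item up to homotopy, $X_i$ is obtained from $Y_i$ by attaching cells of dimension at least $n-r$.
\end{enumerate}
Start with $X_0 = B \times [0,1]$. Suppose that the next cell has dimension $j$. Since $j-1 < n-r-1$, condition (2) allows us to deform its attaching map to a map $\alpha : S^{j-1} \to Y_i$. It also shows that $Y_i$ is connected.

If $j \leq 2$, then $X_i$ is still a manifold, and we attach an ordinary oriented handle. For $j=2$ the attaching circle can be embedded with trivial normal bundle. Since $\pi_1SO \to \pi_1SG$ is an isomorphism, its framing can be chosen so that (1) holds.

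Suppose that $j \geq 3$, and put $q = n-j \geq j+1$. We have $n-1 \geq 2(j-1)+2$, so Theorem \ref{embed} applies to $\alpha$. It gives a decomposition $Y_i \simeq S^{j-1} \cup_A C$. By Spivak's criterion \cite{Spivak}, $A \to S^{j-1}$ is, up to homotopy, a spherical fibration with fibre $S^{q-1}$. It is stably inverse to $\alpha^*\nu$, so it is stably trivial.

Let $G(q)$ be the monoid of self-equivalences of $S^{q-1}$. The stabilization map $G(q) \to G$ is $(q-1)$-connected, and $q-1 \geq j$. Hence there is a fibre homotopy equivalence $A \simeq S^{j-1} \times S^{q-1}$, and every stable trivialization is realized by such an equivalence. Use one to form
$$
X_{i+1} = X_i \cup_{S^{j-1} \times D^q} (D^j \times D^q), \qquad Y_{i+1} = C \cup_A (D^j \times S^{q-1}).
$$
By the sum theorem \cite[Theorem 2.1]{Wall67}, $(X_{i+1}, B \sqcup Y_{i+1})$ is a Poincar\'e pair, and $X_{i+1} \simeq Z_{i+1}$ rel $B$. Its Spivak fibration is obtained by gluing that of $X_i$ to the trivial fibration over the handle, using the stable trivialization of $\alpha^*\nu$ determined by the product structure on $A$. We choose this to be the trivialization given by the extension of $\nu$ over the cell. Then (1) holds.

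In all cases the union of $Y_i$ and the handle is obtained from $Y_{i+1}$ by attaching one cell of dimension $n-j \geq n-r$. So (2) holds as well.
\end{proof}

\section{Actions on manifolds} \label{actions}

\begin{proof}[Proof of Theorem \ref{main}]
Apply Proposition \ref{construction} with $b = n-1$, and put $\pi = \pi_1Z$. Part (3) of the theorem is contained in Proposition \ref{construction}(1). Part (1) follows from Proposition \ref{construction}(2) and Proposition \ref{thicken} with $r = m+1$, since $n \geq 2m+3$. Here $Y = B \sqcup Y'$.

For (2), suppose that $\pi$ acts properly on an acyclic $d$-manifold $E$. Passing to the interior, we may assume that $E$ has no boundary. The action is free, since $\pi$ is torsion-free. So $E/\pi$ is a manifold, and the classifying map $c : E/\pi \to Z$ has acyclic homotopy fibre.

There is a topological bundle $\xi$ over $Z$ with $c^*\xi \cong \tau_{E/\pi}$. If $E$ is contractible this is clear, as $c$ is then a homotopy equivalence. In general the kernel of $\pi_1(c)$ is perfect and $\pi_1BTOP$ is abelian, so it follows from the universal property of acyclic maps \cite{HH}.

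Since $\pi_1B$ is a subgroup of $\pi$, we can form the $d$-manifold $W = E/\pi_1B$. Its classifying map $W \to B$ is a homology isomorphism, and it pulls $\xi|_B$ back to $\tau_W$. By Lemma \ref{whitney}, the class $w(\xi|_B)w(B)^{-1}$ vanishes in degrees greater than $d-(n-1)$. By Proposition \ref{construction}(3), this class agrees with $w(B)^{-1}$ in degrees less than $2m$. By Proposition \ref{construction}(4), it is nonzero in degree $2m-2$. Therefore $d-(n-1) \geq 2m-2$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{sharp}]
The fundamental group of an aspherical manifold acts properly on its universal cover. So (1) and (2) follow from Theorem \ref{main}, with $m=4$ and with $m = 2^{k-1}$ respectively.

For (3), we may assume that $X$ is connected. Since $Y$ is nonempty, duality shows that the cohomology of $X$ with any local coefficients vanishes in degrees at least $n$. So $X$ is homotopy equivalent to a finite complex of dimension $n-1$ \cite{Wall65}. By a theorem of Stallings (see \cite{DR}), this complex is homotopy equivalent to a compact polyhedron in $\R^{2n-2}$. A regular neighborhood of that polyhedron is the required manifold.
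\end{proof}

\begin{remark}
For general $n \geq 11$ one can choose $m$ with $2m \leq n-3 < 4m$. The lower bound in Theorem \ref{main} then exceeds $3(n-3)/2$.

One of the two boundary components of our pair is the closed aspherical manifold $B$, and it is $\pi_1$-injective. The existence theorem of \cite{DH1} assumes that the whole boundary is a manifold. Theorem \ref{main}, whose proof does not use the FJC, shows that having one manifold component does not suffice even to realize the group.
\end{remark}

\section{Embeddings in Poincar\'e duality groups} \label{overgroups}

The argument of Section \ref{actions} used only a topological bundle with the correct Stiefel-Whitney classes. We show that an aspherical Poincar\'e complex with injective assembly map carries such a bundle. We do not claim that its Spivak fibration is reducible; see \cite{HLWW} for the difficulties with that statement.

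We recall some of Ranicki's theory \cite[\S\S16, 17]{Ranicki}; see also \cite{KMM}. Let $\bfL$ be the periodic quadratic $L$-spectrum of $\Z$, and let $\bfL\langle 1 \rangle$ be its $1$-connective cover. There is a universal class $t \in H^1(MSG;\bfL\langle 1 \rangle)$ with the following property. An oriented spherical fibration $\nu$ over a finite complex admits a reduction to a topological bundle if and only if the pullback $t(\nu)$ to its Thom spectrum vanishes. If $\nu$ is the Spivak fibration of a finite oriented Poincar\'e complex $M$ of dimension $d \geq 5$, then $t(\nu)$ is Spanier-Whitehead dual to a class $t(M) \in H_{d-1}(M;\bfL\langle 1 \rangle)$. This class is the image of the total surgery obstruction, and so it assembles to zero in $L_{d-1}(\Z\pi_1M)$.

\begin{lemma} \label{twolocal}
Let $M$ be a finite connected oriented Poincar\'e complex of dimension $d \geq 5$, and suppose that the assembly map $H_{d-1}(M;\bfL) \to L_{d-1}(\Z\pi_1M)$ is injective. Then there is a topological bundle $\xi$ over $M$ with $w(\xi) = w(M)$.
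\end{lemma}

\begin{proof}
Let $\nu$ be the Spivak fibration. By hypothesis, $t(M)$ maps to zero in $H_{d-1}(M;\bfL)$. After localization at $2$, the spectrum $\bfL$ is a generalized Eilenberg-MacLane spectrum \cite{TW}, so $\bfL\langle 1 \rangle \to \bfL$ has a left inverse. Hence $t(M)$ and $t(\nu)$ have odd order.

Split $BSG \simeq G' \times G''$ into its $2$-primary and odd-primary factors, and write $\nu = \nu' + \nu''$ accordingly. The fibration $\nu''$ has odd order, so $w(\nu'') = 1$ and $w(\nu') = w(\nu)$. It therefore suffices to show that $\nu'$ admits a topological reduction; we can then take $\xi$ to be the inverse of a reduction.

Let $M' \to M$ be the homotopy fibre of $\nu'' : M \to G''$. The space $\Omega G''$ is connected and has finite homotopy groups of odd order. So $M' \to M$ is an isomorphism on homology with $\Z_{(2)}$ coefficients.

Let $F$ be a finite subcomplex of a CW model for $M'$. The pullbacks of $\nu$ and $\nu'$ to $F$ agree; call them $\nu_F$. The class $t(\nu_F)$ has odd order, because it is pulled back from $t(\nu)$. It is also pulled back from the Thom spectrum over $G'$. After inverting $2$, that spectrum is equivalent to its bottom cell, on which $t$ vanishes. So $t(\nu_F)$ is also annihilated by a power of $2$. Hence $t(\nu_F) = 0$, and $\nu_F$ admits a topological reduction.

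The obstruction to reducing $\nu'$ is its image $o$ in $[M,B(G/TOP)]$, where we use the infinite loop structure given by Whitney sum. The element $o$ is $2$-primary torsion, and we have shown that it vanishes on every such $F$. Since $M$ is finite, the $2$-local equivalence $\Sigma^\infty M \to \Sigma^\infty M'$ factors $2$-locally through some $\Sigma^\infty F$. For this $F$, restriction to $F$ is injective on the $2$-localization of $[M,B(G/TOP)]$. Therefore $o = 0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{closed}]
Let $M$ be a finite simplicial $K(\Gamma,1)$. It is an oriented Poincar\'e complex of dimension $d$, and $d \geq n-1$ because $\Gamma$ contains $\pi_1B$. Lemma \ref{twolocal} gives a topological bundle $\xi$ over $M$ with $w(\xi) = w(M)$. Pull $\xi$ back along the map $Z \to M$ induced by $\pi \subset \Gamma$. By Proposition \ref{construction}(3), the pullback of $w_j(M)$ to $B$ vanishes for $0 < j < 2m$.

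The covering space $W$ of $M$ with group $\pi_1B$ is homotopy equivalent to $B$. So $w(W)w(B)^{-1}$ is nonzero in degree $2m-2$, by Proposition \ref{construction}(4). Lemma \ref{whitney} now gives $d-(n-1) \geq 2m-2$.
\end{proof}

\begin{remark}
We close with three questions which our method leaves open.
\begin{enumerate}
\item Does the Question of the introduction have a negative answer for $5 \leq n \leq 10$? We attach cells of dimension five, and need them to lie below the middle dimension.
\item Can the groups in Theorem \ref{main} be chosen word hyperbolic, or residually finite?
\item The proof of Theorem \ref{closed} depends on the splitting of $\bfL$ at the prime $2$, and there is no such splitting at odd primes. Is there an aspherical Poincar\'e pair whose group is obstructed only at odd primes, and which does embed in a finitely presented Poincar\'e duality group of the same dimension? If that group acts properly on no contractible manifold of this dimension, the result would be a counterexample to Wall's conjecture.
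\end{enumerate}
\end{remark}

\end{document}
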